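\documentclass[12pt]{article}

\usepackage{algpseudocode}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Spanning a matrix algebra\\ with words of linear length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  Given a set $S$ of $n\times n$ matrices over a field, we ask for the
  least $\ell$ such that the words of length at most $\ell$ in $S$ span
  the algebra which $S$ generates. Paz conjectured in 1984 that
  $\ell\leq 2n-2$. Pappacena proved that $\ell=O(n^{3/2})$, and Shitov
  that $\ell=O(n\log n)$.

  In this paper we show that $\ell<\sqrt5\,n-1$, for every $S$ and over
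  every field. This settles the question of whether the length is linear
  in $n$, and it comes within $12\%$ of the conjectured constant.
  It follows that words of linear length suffice in Specht's criterion for
  unitary similarity.

  The proof resembles the deep sifting of Beals, with sets of points replaced by
  spaces of matrices. Sifting either reaches the whole algebra with short
  words or produces a certificate, in the form of a long chain of
  subspaces. We show that no such chain exists in a full matrix algebra.
\end{abstract}

\section{Introduction}
\subsection{Background}
Let $F$ be a field and let $S\subseteq M_n(F)$. Let $L$ be the linear span
of $S$ and the identity. For subspaces $U$ and $V$ of $M_n(F)$ we write $UV$
for the span of the products $uv$. Put $A_0=F\cdot 1$ and $A_j=L^j$, so that
$A_j$ is spanned by the words of length at most $j$ in $S$. These spaces
increase strictly until they reach the unital algebra $A$ generated by $S$.
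The least $\ell$ with $A_\ell=A$ is the {\em length}\/ $\ell(S)$. We shall
keep track of the increments
$$p(0)=1,\qquad p(j)=\dim A_j-\dim A_{j-1}\quad (j\geq 1),$$
whose sum is at most $n^2$.

Paz~\cite{Paz} proved that $\ell(S)\leq\lceil (n^2+2)/3\rceil$, and
conjectured that $\ell(S)\leq 2n-2$. This value is attained by a nilpotent
Jordan block together with the matrix unit in the opposite corner.
Pappacena~\cite{Pappacena} lowered the bound to $O(n^{3/2})$, using the fact
that a long word which cannot be shortened is nearly periodic.
Shitov~\cite{Shitov} obtained
$$\ell(S)\leq 2n\log_2 n+4n-4,$$
and a recent preprint of Sprung~\cite{Sprung} makes a log-log saving over
this. Linear bounds are known under additional hypotheses. For example,
Guterman, Laffey, Markova and \v{S}migoc~\cite{GLMS} proved the conjecture
for generating sets of $M_n(F)$ which contain a nonderogatory matrix. To our
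knowledge no linear bound was known in general.

The arguments of Pappacena and Shitov look for a matrix of small rank in some
$A_j$. Shitov halves the rank repeatedly, and the number of halvings is the
source of his logarithm. We do not look for matrices of small rank. We show
instead that $p(j)$ cannot be small unless $j$ is close to $0$ or to $\ell(S)$.
Since the increments sum to at most $n^2$, this bounds the length.

\subsection{Subspaces and sifting}
Our argument resembles the {\em deep sifting}\/ procedure of
Beals~\cite{Beals}, which was designed for finding blocks of imprimitivity.
At each level of a stabilizer chain it keeps a set $\Delta$ of points, and it
compares $\Delta$ with a translate $\Delta^g$. Either the union replaces
$\Delta$, or the overlap is used to pass to a deeper level. Words can become
long only if the number of levels becomes large. So a run with a threshold
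either finishes with short words, or hands back a certificate, namely a long
nonredundant partial base. Beals then plays the certificate against a
structure theorem for primitive groups~\cite{KRD} to obtain a block.

Our plan is similar, with subspaces in place of sets. The role of the level
is taken by the {\em boundary}\/ of a subspace $U\subseteq A$,
$$\partial U=\dim UL-\dim U,$$
a smaller boundary being a deeper level. We compare $U$ with its left
translates $xU$, for $x\in L$. At the price of one letter we either move to a
deeper level, or enlarge the subspace without increasing its boundary. The
first can happen only as often as the initial boundary allows. If the second
happens for too long, we obtain the following certificate.

\begin{definition}\label{regular}
  Let $m$ and $\kappa$ be positive integers. A {\em regular chain}\/ of
  length $m$ and width $\kappa$ is a sequence of subspaces
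  $U_0\subseteq U_1\subseteq\cdots\subseteq U_m$ of $A$, with $1\in U_0$,
  such that:
  \begin{enumerate}
  \item $LU_a\subseteq U_{a+1}$ for $0\leq a<m$.
  \item $\partial U_a=\kappa$ for $0\leq a\leq m$.
  \item $\partial Z\geq\kappa$ for every subspace $Z$ with
    $U_0\subseteq Z\subseteq U_m$.
  \end{enumerate}
\end{definition}

The resemblance to~\cite{Beals} lies in this scheme and its accounting. The lemmas
which make it work for subspaces are different. They rest on the submodularity
of $\partial$, in the manner of Hamidoune's isoperimetric
method~\cite{Hamidoune} and its linear versions~\cite{BSZ,BeckLecouvey}.

\subsection{Algebras of linear growth}
Suppose that $A=M_n(F)$. From a regular chain of width $\kappa$ we construct an
action of the generators on a space of dimension $\kappa$ over a division ring.
(The idea that a stretch of constant growth defines a genuine module is
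familiar from Gotzmann's persistence theorem~\cite{Gotzmann} and from the flat
extensions of Curto and Fialkow~\cite{CurtoFialkow}.) If the chain is long, the
algebra $B$ generated by this action satisfies enough of the relations of $A$ to
have linear growth, and it maps onto $A$. Prime algebras of linear growth were
described by Small and Warfield~\cite{SmallWarfield}, and their theorem forces
$n\leq\kappa$. So a long certificate of small width cannot exist, and sifting
must finish. This gives:

\begin{theorem}\label{growth}
  Let $S$ generate $M_n(F)$, where $n\geq 2$. Let $i$ be the least positive
  integer with $p(i)\leq i$, and let $m=\max(i,n)$. If $j\geq 1$ and
  $p(j)<\min(j,n)$, then
  $$\ell(S)\leq\max\bigl(\,j-1+p(j),\;\; m-2+2p(j)\,\bigr).$$
\end{theorem}

Summing the resulting lower bounds on $p(j)$, we obtain our main result:

\begin{theorem}\label{main}
  For every field $F$ and every $S\subseteq M_n(F)$,
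  $$\ell(S)<\sqrt5\,n-1.$$
\end{theorem}

We do not reach the value $2n-2$ of Paz's conjecture; in
Section~\ref{conclusion} we point out where the loss occurs.

\subsection{Organization}
Section~\ref{deep} develops sifting for subspaces. Section~\ref{chains} rules
out long regular chains of small width and proves Theorem~\ref{growth}.
Section~\ref{length} deduces Theorem~\ref{main} and applies it to traces of words.

The dimensions of the $A_j$ are unchanged by an extension of scalars, so we
assume from now on that $F$ is algebraically closed. Until
Section~\ref{reducible} we also assume that $A=M_n(F)$ and $n\geq 2$. We fix
a basis $x_0=1,x_1,\ldots,x_d$ of $L$. After adding scalars to
$x_1,\ldots,x_d$ we may suppose that every $x_c$ is invertible.

\section{Deep Sifting of Subspaces}\label{deep}
\subsection{Boundaries}
Note that $\partial A_{j-1}=p(j)$. We need three further properties of the
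boundary.

\begin{proposition}\label{boundary}
  Let $U$ and $V$ be subspaces of $A$.
  \begin{itemize}
  \item[(a)] $\partial(U+V)+\partial(U\cap V)\leq\partial U+\partial V$.
  \item[(b)] $\partial(xU)=\partial U$ for every invertible $x\in A$.
  \item[(c)] If $1\in U$, then $\partial U=0$ if and only if $U=A$.
  \end{itemize}
\end{proposition}
\begin{proof}
  Part (a) follows from $(U+V)L=UL+VL$ and $(U\cap V)L\subseteq UL\cap VL$.
  Part (b) follows from $(xU)L=x(UL)$. For (c), the equation $\partial U=0$
  says that $U$ is a right ideal.
\end{proof}

Let $\mathcal Z$ be a nonempty family of subspaces closed under sums and
intersections. By (a), if two members of $\mathcal Z$ have the least possible
boundary then so does their intersection. So among the members of least boundary
there is one contained in all the others. We call it the {\em least
minimizer}\/ of $\mathcal Z$.

\subsection{Deep sifting}
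Call a subspace $T$ {\em settled}\/ if $\partial Z\geq\partial T$ whenever
$T\subseteq Z\subseteq LT$. If $T$ is not settled, one letter takes us to a
deeper level. The next lemma says what to do if it is.

\begin{lemma}\label{extend}
  Let $T$ be settled, with $A_t\subseteq T$ and $1\leq\partial T\leq t$.
  Then for some $s$ with $0\leq s\leq\partial T-1$ there is a regular chain
  $$U_s\subseteq U_{s+1}\subseteq\cdots\subseteq U_{t+1},$$
  of width at most $\partial T$, such that
  $A_{t+1}\subseteq U_{t+1}\subseteq LT$.
\end{lemma}
\begin{proof}
  For $0\leq a\leq t+1$ let $\mathcal Z_a$ be the family of subspaces $Z$ with
  $A_a\subseteq Z\subseteq LT$. For $a\leq t$ let $U_a$ be the least minimizer
  of $\mathcal Z_a$, and let $\kappa_a=\partial U_a$.

  First, $U_a\subseteq T$. Indeed $\partial(U_a+T)\geq\partial T$ because $T$ is
  settled, so Proposition~\ref{boundary}(a) gives
  $\partial(U_a\cap T)\leq\kappa_a$, and $U_a\cap T\in\mathcal Z_a$.
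  Since $T\neq A$ and $1\in U_a$, we have $\kappa_a\geq 1$. The families
  $\mathcal Z_a$ decrease and $T\in\mathcal Z_t$, so
  $$1\leq\kappa_0\leq\kappa_1\leq\cdots\leq\kappa_t\leq\partial T.$$
  As $\partial T\leq t$, there is an $s\leq\partial T-1$ with
  $\kappa_s=\kappa_{s+1}$. Call this value $\kappa$.

  Next, $LU_a\subseteq U_{a+1}$ for $a<t$. Let $x$ be one of the $x_c$. The
  space $xU_a+U_{a+1}$ lies in $\mathcal Z_{a+1}$, so its boundary is at least
  $\kappa_{a+1}$. By Proposition~\ref{boundary}(a) and (b),
  $$\partial(U_a\cap x^{-1}U_{a+1})=\partial(xU_a\cap U_{a+1})\leq\kappa_a.$$
  The space on the left contains $A_a$, so it lies in $\mathcal Z_a$. By the
  choice of $U_a$ it equals $U_a$, that is, $xU_a\subseteq U_{a+1}$.

  Finally, suppose that $s<a\leq t$ and $\kappa_a=\kappa$. We claim that
  $\partial(LU_a)=\kappa$. Add the translates one at a time, putting
  $$Z_c=x_0U_a+x_1U_a+\cdots+x_cU_a.$$
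  For $c\geq 1$ we have $x_cU_{a-1}\subseteq U_a\subseteq Z_{c-1}$. So
  $x_c^{-1}(Z_{c-1}\cap x_cU_a)$ lies between $U_{a-1}$ and $U_a$. It therefore
  belongs to $\mathcal Z_s$, and its boundary is at least $\kappa$. Hence
  $$\partial Z_c\leq\partial Z_{c-1}+\partial(x_cU_a)
    -\partial(Z_{c-1}\cap x_cU_a)\leq\partial Z_{c-1},$$
  and so $\partial(LU_a)=\partial Z_d\leq\partial Z_0=\kappa$. Since
  $LU_a\in\mathcal Z_{a+1}\subseteq\mathcal Z_s$, equality holds, as claimed. If
  $a<t$, it also follows that $\kappa_{a+1}=\kappa$.

  By induction $\kappa_a=\kappa$ for $s\leq a\leq t$, and $U_{t+1}=LU_t$ also has
  boundary $\kappa$. Every subspace between $U_s$ and $U_{t+1}$ belongs to
  $\mathcal Z_s$, so the chain is regular.
\end{proof}

The sifting procedure is shown in Figure~\ref{deepsift}. Its input is an index
$j$ with $p(j)<j$, and a threshold $m$ for the length of a chain. It keeps a
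subspace $T$, an integer $t$ such that $T$ contains all words of length $t$, and
the number $e$ of descents made so far. We use it only as a proof, and are not
concerned with its running time.

\begin{figure}[ht]
\begin{algorithmic}
\Procedure{SiftSubspace}{$j,m$}
  \State $T\gets A_{j-1}$;\quad $t\gets j-1$;\quad $e\gets 0$
  \While{$\partial T>0$}
    \If{$T$ is not settled}
      \State Select $Z$ with $T\subseteq Z\subseteq LT$ and
        $\partial Z<\partial T$
      \State $T\gets Z$;\quad $e\gets e+1$
    \Else
      \State Construct $U_s,\ldots,U_{t+1}$ by Lemma~\ref{extend}
      \If{$t+1-s\geq m$}
        \State {\bf return} the chain $U_s,\ldots,U_{t+1}$
      \EndIf
      \State $T\gets U_{t+1}$;\quad $t\gets t+1$
    \EndIf
  \EndWhile
  \State {\bf return} the bound $t+e$
\EndProcedure
\end{algorithmic}
\caption{Pseudocode for sifting a subspace}\label{deepsift}
\end{figure}

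\subsection{Outcomes of sifting}
Each pass through the loop costs one letter. A descent is paid for by a drop in
the boundary, and the number of the other passes is limited by the threshold.

\begin{lemma}\label{dichotomy}
  Let $j$ and $m$ be positive integers with $p(j)<j$. Then at least one of the
  following holds:
  \begin{enumerate}
  \item $\ell(S)\leq\max(j-1,\;m-2+p(j))+p(j)$.
  \item There is a regular chain of length at least $m$ and width at most
    $p(j)$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  We run the procedure. It maintains the conditions
  $$A_t\subseteq T\subseteq A_{t+e},\qquad \partial T+e\leq p(j).$$
  They hold at the start. In each pass the new $T$ lies in $LT$, and $t+e$
  increases by one. When $e$ increases, $\partial T$ decreases. When $t$
  increases, Lemma~\ref{extend} shows that $\partial T$ does not increase and that
  the new $T$ contains $A_{t+1}$. That lemma is always applicable, since
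  $\partial T\leq p(j)\leq j-1\leq t$.

  If a chain is returned, we have the second outcome. Suppose not. Whenever
  $t$ is increased, its new value satisfies
  $$t+1\leq m-1+s\leq m-2+p(j).$$
  So $t\leq\max(j-1,\,m-2+p(j))$ and $e\leq p(j)$ throughout, and the procedure
  terminates. At that point $\partial T=0$, so $A=T\subseteq A_{t+e}$.
\end{proof}

\section{Ruling out long chains}\label{chains}
We now show that the second outcome of Lemma~\ref{dichotomy} does not occur for
the parameters of Theorem~\ref{growth}. We begin with two lemmas which do not
mention chains.

\subsection{Pencils}
A {\em pencil}\/ of size $q$ is a tuple $Q=(Q_0,\ldots,Q_d)$ of $q\times q$
matrices over $F$. These act on row vectors, and kernels are taken accordingly.
For a tuple $Y=(Y_0,\ldots,Y_d)$ of $k\times k$ matrices we put
$$Q(Y)=\sum_{c=0}^d Q_c\otimes Y_c .$$
We write $X$ for the pencil $(x_0,\ldots,x_d)$ of size $n$. Note that
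$X(I,0,\ldots,0)$ is the identity. The following theorem is the basic fact about
noncommutative rank; see~\cite{IQS} for a proof in all characteristics and for
its history.

\begin{proposition}[\cite{IQS}]\label{ncrank}
  Let $Q$ be a pencil of size $q$ such that $\dim\sum_c ZQ_c\geq\dim Z$ for every
  subspace $Z$ of $F^q$. Then $Q(Y)$ is invertible for some tuple $Y$ of square
  matrices over $F$.
\end{proposition}

Passing to $Y\otimes I$, we see that the same then holds in every size which is a
multiple of the size of $Y$.

Call a vector $\sum_r v_r\otimes e_r\in F^n\otimes F^k$ {\em full}\/ if the $v_r$
span $F^n$; here $e_1,\ldots,e_k$ is the standard basis. The next lemma separates
$X$ from any smaller pencil. It is close to results of Klep and
Vol\v{c}i\v{c}~\cite{KlepVolcic} on the singular loci of pencils.

\begin{lemma}\label{point}
  Let $Q$ be a pencil of size $q<n$ which is invertible at some tuple of size
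  $k_0$. Then there is a tuple $Y^0$ over $F$, whose size is a multiple of $k_0$,
  such that $Q(Y^0)$ is invertible, $X(Y^0)$ is singular, and every nonzero vector
  in the kernel of $X(Y^0)$ is full.
\end{lemma}
\begin{proof}
  Let $k=nk_0$. Choose $Y$ of size $k$ with both $Q(Y)$ and $X(Y)$ invertible;
  each requirement is a nonempty Zariski open condition. For $R\in\{Q,X\}$ and
  each triple $\gamma=(c,u,v)$, with $0\leq c\leq d$ and $1\leq u,v\leq k$, put
  $$Z_\gamma^R=(R_c\otimes E_{uv})\,R(Y)^{-1},$$
  where $E_{uv}$ is a matrix unit.

  The nonempty words in the $Z^X_\gamma$ span $M_{nk}(F)$. Indeed their span is
  closed under multiplication, and it contains $X(Y)^{-1}$ because $x_0=1$. By the
  Cayley--Hamilton theorem it contains $X(Y)$. So it contains every
  $x_c\otimes E_{uv}$, and these generate $M_n(F)\otimes M_k(F)$.

  Since $k\geq n$, the full vectors form a nonempty open subset of
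  $F^n\otimes F^k$, and so they include a basis. Choose a noncommutative polynomial
  $f$, without constant term, such that $f(Z^X)$ has these basis vectors as
  eigenvectors, with $nk$ distinct nonzero eigenvalues. The matrix $f(Z^Q)$ has at
  most $qk<nk$ eigenvalues. So after rescaling $f$ we may assume that $1$ is an
  eigenvalue of $f(Z^X)$ but not of $f(Z^Q)$.

  We now linearize $f$. Form a directed graph with a base vertex $0$ and, for each
  term $\alpha\,\gamma_1\gamma_2\cdots\gamma_r$ of $f$, a closed path from $0$
  through $r-1$ new vertices. Label its edges $\gamma_1,\ldots,\gamma_r$. Give the
  first edge weight $\alpha$ and the others weight $1$. Let $T_\gamma$ be the
  weighted adjacency matrix of the edges labelled $\gamma$, and put
  $$Y^0_c=Y_c\otimes I-\sum_{u,v}E_{uv}\otimes T_{(c,u,v)}.$$
  Then for $R\in\{Q,X\}$,
  $$R(Y^0)=\Bigl(I-\sum_\gamma Z^R_\gamma\otimes T_\gamma\Bigr)
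    \bigl(R(Y)\otimes I\bigr).$$
  The second factor is invertible. A row vector $\xi$ has one component for each
  vertex. It is killed by the first factor exactly when its components along each
  path are $\alpha\,\xi_0Z^R_{\gamma_1}$,
  $\alpha\,\xi_0Z^R_{\gamma_1}Z^R_{\gamma_2},\ldots$, and $\xi_0=\xi_0f(Z^R)$.
  For $R=Q$ this forces $\xi=0$. For $R=X$ there are nonzero solutions. In each of
  them $\xi_0$ is full, and therefore so is $\xi$.
\end{proof}

\subsection{Linear growth over a division ring}
A finitely generated $F$-algebra has {\em linear growth}\/ if the words of length
at most $h$ in its generators span a space of dimension $O(h)$. We use two
published results. The first is the combinatorial part of Bergman's gap theorem.

\begin{proposition}[{Bergman; see \cite[Lemma 2.4]{KrauseLenagan}}]\label{bergman}
  Let $W$ be a set of words over a finite alphabet which contains every contiguous
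  subword of each of its members. If for some $i\geq 1$ there are at most $i$ words
  of length $i$ in $W$, then the number of words of length $h$ in $W$ is bounded
  independently of $h$.
\end{proposition}

\begin{proposition}[\cite{SmallWarfield}]\label{smallwarfield}
  A finitely generated prime algebra of Gelfand--Kirillov dimension one is a
  finitely generated module over its center.
\end{proposition}

\begin{lemma}\label{degree}
  Let $D$ be a division algebra over $F$, and let $N$ be a vector space of
  dimension $\kappa$ over $D$. Let $B$ be a finitely generated unital $F$-algebra
  of $D$-linear maps of $N$. If $B$ has linear growth and maps onto $M_n(F)$, then
  $n\leq\kappa$.
\end{lemma}
\begin{proof}
  Take a maximal chain of $B$-invariant $D$-subspaces of $N$. The annihilators of
  its factors, multiplied in a suitable order, give zero. The kernel of
  $B\to M_n(F)$ is a prime ideal, so it contains one of them. Replace $N$ by that
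  factor and $B$ by its image. Now $JN=N$ for every nonzero ideal $J$ of $B$, so
  $B$ is prime.

  If $B$ is finite dimensional then $B\cong M_r(F)$ for some $r$. Otherwise it has
  Gelfand--Kirillov dimension one. By Proposition~\ref{smallwarfield}, its center is
  then a domain whose field of fractions $F'$ has transcendence degree one over $F$,
  and inverting the nonzero central elements of $B$ gives a central simple algebra
  over $F'$. By Tsen's theorem this algebra is $M_r(F')$ for some $r$.

  So in either case $B$ lies in some $M_r(F')$, and it contains a nonzero scalar
  multiple of each element of $M_r(F')$. By the Amitsur--Levitzki theorem $B$
  satisfies the standard identity of degree $2r$. Hence so does $M_n(F)$, which
  gives $n\leq r$. Also $B$ contains a multiple $z$ of a nilpotent Jordan block,
  with $z^{r-1}\neq 0=z^r$. A nilpotent $D$-linear map of $N$ satisfies
  $z^\kappa=0$, so $r\leq\kappa$.
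\end{proof}

\subsection{The action defined by a chain}
Fix a regular chain $U_0,\ldots,U_m$ of width $\kappa$. For $0\leq a<m$, right
multiplication by $x_0,\ldots,x_d$ induces linear maps
$$U_{a+1}/U_a\longrightarrow U_{a+1}L/U_aL.$$
Since $\partial U_a=\partial U_{a+1}$, the two sides have the same dimension $q_a$.
We have $q_a\geq 1$, as otherwise $U_a$ would be a left ideal containing $1$. After
a choice of bases these maps form a pencil $Q^a$ of size $q_a$. If
$U_a\subseteq Z\subseteq U_{a+1}$, then
$$\dim ZL/U_aL=\dim Z/U_a+\partial Z-\kappa\geq\dim Z/U_a.$$
So every $Q^a$ satisfies the hypothesis of Proposition~\ref{ncrank}.

Let $\Lambda$ be any vector space over $F$, with linear maps $Y_0,\ldots,Y_d$
acting on the right. Define a linear map $P$ of $A\otimes\Lambda$ by
$$P(z\otimes v)=\sum_c zx_c\otimes vY_c.$$
It commutes with left multiplication by $A$, and it restricts to maps
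$$U_a\otimes\Lambda\longrightarrow U_aL\otimes\Lambda.$$
Let $K_a(\Lambda)$ and $C_a(\Lambda)$ be the kernel and the cokernel of this
restriction. Since $x_cU_a\subseteq U_{a+1}$, left multiplication by $x_c$ maps
$K_a(\Lambda)$ into $K_{a+1}(\Lambda)$, and it induces a map
$$\lambda_c\colon C_a(\Lambda)\to C_{a+1}(\Lambda).$$
The map $\iota=\lambda_0$ is induced by inclusion, and
$\iota\lambda_c=\lambda_c\iota$ wherever both sides are defined.

The map induced by $P$ on the quotients is $Q^a(Y)$. Suppose that it is bijective.
By the snake lemma, $K_a(\Lambda)=K_{a+1}(\Lambda)$ and $\iota$ is bijective. We
may then let the free algebra $\Phi=F\langle X_1,\ldots,X_d\rangle$ act on
$C_a(\Lambda)$, with $X_c$ acting as $\iota^{-1}\lambda_c$. We shall compare this
action for generic $Y$ with the action at the point given by Lemma~\ref{point}.
For $f\in\Phi$ we write $f(x)$ for $f(x_1,\ldots,x_d)\in A$.

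\begin{lemma}\label{nochain}
  Let $i\geq 1$ satisfy $p(i)\leq i$. Then every regular chain of length at least
  $\max(i,n)$ has width at least $n$.
\end{lemma}
\begin{proof}
  We keep the notation above, with $m\geq\max(i,n)$. The $q_a$ sum to less than
  $n^2$ and there are at least $n$ of them, so we may fix $b$ with $q_b<n$. By
  Proposition~\ref{ncrank} there is a $k_0$ such that each $Q^a$ is invertible at
  some tuple of size $k_0$. Apply Lemma~\ref{point} to $Q^b$, and let $k$ be the
  size of the resulting tuple $Y^0$.

  \medskip
  {\em The generic action.}
  Let $Y_0,\ldots,Y_d$ be $k\times k$ matrices whose entries are independent
  indeterminates, and let $K$ be the field of rational functions in these entries.
  By a theorem of Amitsur (see~\cite[Chapter 3]{Rowen}), the $F$-algebra generated
  by the $Y_c$ is contained in a division subalgebra $D$ of $M_k(K)$. Take
  $\Lambda=D$, with the $Y_c$ acting by right multiplication. All the maps above
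  are then linear for left multiplication by $D$.

  The determinants of $X(Y)$ and of the $Q^a(Y)$ are nonzero polynomials, because
  $k_0$ divides $k$. So $P$ and the maps $Q^a(Y)$ are injective. Counting dimensions
  over $D$, we see that each $C_a(D)$ has dimension $\kappa$ and that each $Q^a(Y)$
  is bijective. Use $\iota$ to identify $C_0(D),\ldots,C_m(D)$ with a single space
  $N$. Since $\iota\lambda_c=\lambda_c\iota$, the actions of $\Phi$ on
  $C_0(D),\ldots,C_{m-1}(D)$ become a single action on $N$. Let $B$ be the image of
  $\Phi$ in the algebra of $D$-linear maps of $N$.

  \medskip
  {\em The algebra $B$ has linear growth.}
  Write $[z]$ for the class in $N$ of an element $z\in U_mL\otimes D$. If
  $z\in U_aL\otimes D$ with $a<m$, then $X_c[z]=[x_cz]$. By induction on the length
  of a word,
  $$f\,[z]=[f(x)z]\qquad\text{for }z\in U_0L\otimes D\text{ and }\deg f\leq m.$$
  Every element of $N=C_0(D)$ is of the form $[z]$ with $z\in U_0L\otimes D$. So if
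  $\deg f\leq m$ and $f(x)=0$, then $f$ is zero in $B$.

  Order the words in $X_1,\ldots,X_d$ by length and then lexicographically. Call a
  word {\em normal}\/ for a quotient of $\Phi$ if its image is not a linear
  combination of the images of smaller words. Subwords of normal words are normal,
  and the normal words of length at most $h$ give a basis for the span of all words
  of length at most $h$. In particular, exactly $p(i)$ words of length $i$ are
  normal for $A$. Every other word of length $i$ is rewritten by a relation of
  degree $i\leq m$, which also holds in $B$. So at most $p(i)\leq i$ words of length
  $i$ are normal for $B$. By Proposition~\ref{bergman}, $B$ has linear growth.

  \medskip
  {\em The action at $Y^0$.}
  Now take $\Lambda=F^k$, with the tuple $Y^0$. Then $Q^b(Y^0)$ is bijective, and
  $P$ is right multiplication by $X(Y^0)$. We claim that $K_b(F^k)=0$.

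  Since $K_b(F^k)=K_{b+1}(F^k)$, this space is stable under left multiplication by
  each $x_c$, and hence by $A$. Write $A=V\otimes F^n$, where $V$ is the space of
  columns. A left submodule of $V\otimes F^n\otimes F^k$ has the form $V\otimes Z$.
  If $K_b(F^k)$ were nonzero, it would therefore contain $V\otimes\xi$ for some
  nonzero $\xi=\sum_r v_r\otimes e_r$ in the kernel of $X(Y^0)$. As
  $K_b(F^k)\subseteq U_b\otimes F^k$, we would have $V\otimes v_r\subseteq U_b$ for
  all $r$. But $\xi$ is full, so this gives $U_b=A$, contrary to
  $\partial U_b=\kappa\geq 1$. This proves the claim.

  Let $E$ be the cokernel of $P$ on the whole of $A\otimes F^k$. It is a left
  $A$-module, and it is nonzero because $X(Y^0)$ is singular. Inclusion induces a map
  $$\pi\colon C_b(F^k)\to E.$$
  The corresponding map on $C_{b+1}(F^k)$ composes with $\lambda_c$ to give
  $x_c\pi$, for $c=0,\ldots,d$. It follows that $\pi(fw)=f(x)\pi(w)$ for all
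  $f\in\Phi$ and $w\in C_b(F^k)$. So the image of $\pi$ is a submodule. It contains
  the classes of $1\otimes F^k$, which generate $E$, and so $\pi$ is surjective.
  Since $A$ is simple, it acts faithfully on $E$. We conclude that
  \begin{equation}\label{special}
    \text{if $f\in\Phi$ annihilates $C_b(F^k)$, then $f(x)=0$.}
  \end{equation}

  \medskip
  {\em The algebra $B$ maps onto $A$.}
  Let $\mathcal O\subseteq K$ be the local ring of the rational functions which are
  defined at $Y^0$. Take $\Lambda=\mathcal O^k$, with the generic tuple $Y$. The
  matrix $Q^b(Y)$ is invertible over $\mathcal O$, so $\Phi$ acts on
  $C_b(\mathcal O^k)$ by $\mathcal O$-linear maps. By the claim above, the map whose
  cokernel is $C_b(\mathcal O^k)$ is injective modulo the maximal ideal. Hence
  $C_b(\mathcal O^k)$ is a free $\mathcal O$-module. Tensor products commute with
  cokernels and respect the maps $\lambda_c$, so as $\Phi$-modules
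  $$K\otimes_{\mathcal O}C_b(\mathcal O^k)=C_b(K^k)=K^k\otimes_D N,\qquad
    F\otimes_{\mathcal O}C_b(\mathcal O^k)=C_b(F^k).$$
  Suppose that $f\in\Phi$ annihilates $N$. Then it annihilates $C_b(K^k)$. This
  contains the free module $C_b(\mathcal O^k)$, which in turn maps onto $C_b(F^k)$.
  So $f$ annihilates $C_b(F^k)$, and $f(x)=0$ by (\ref{special}). Thus the map
  $\Phi\to A$ factors through $B$.

  \medskip
  Lemma~\ref{degree} now gives $n\leq\kappa$, as desired.
\end{proof}

Let $i$, $m$ and $j$ be as in Theorem~\ref{growth}. Since $p(j)<n$,
Lemma~\ref{nochain} excludes the second outcome of Lemma~\ref{dichotomy}. The first
outcome is the inequality of Theorem~\ref{growth}, which is therefore proved.

\section{From growth to length}\label{length}
\subsection{Full matrix algebras}
\begin{lemma}\label{irreducible}
  If $S$ generates $M_n(F)$, then $\ell(S)+1<\sqrt5\,n$.
\end{lemma}
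\begin{proof}
  For $n=1$ the length is zero, so let $n\geq 2$. Put $h=\ell(S)+1$, and suppose
  that $h\geq\sqrt5\,n$. With $i$ and $m$ as in Theorem~\ref{growth}, that theorem
  says that
  \begin{equation}\label{profile}
    p(j)\geq\min\Bigl(j,\;n,\;h-j,\;\frac{h-m+1}{2}\Bigr)\qquad(1\leq j\leq h-1).
  \end{equation}

  Suppose first that $i\leq n$, so that $m=n$. Let
  $g=\lceil(\sqrt5-1)n/2\rceil$, and note that $g\leq n\leq h/2$. As $p(j)$ is an
  integer, (\ref{profile}) gives $p(j)\geq\min(j,h-j,g)$. Summing over $j$,
  $$n^2\geq 1+g(h-g)\geq 1+g(\sqrt5\,n-g)
    \geq 1+\frac{\sqrt5-1}{2}\cdot\frac{\sqrt5+1}{2}\,n^2=1+n^2,$$
  a contradiction.

  Suppose next that $i>n$, so that $m=i$. We have $p(j)\geq j+1$ for $j<i$, and
  these terms contribute at least $i^2/2$ to the dimension. In particular
  $i\leq\sqrt2\,n$. Let $R=\sqrt5\,n-i$, so that $0<R<2n$ and $R\leq h-i$. For
  $i\leq j\leq h-1$, (\ref{profile}) gives $p(j)\geq\min(h-j,R/2)$. These terms
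  contribute at least
  $$\int_0^R\min(u,R/2)\,du=\frac{3R^2}{8}.$$
  So $n^2\geq i^2/2+3(\sqrt5\,n-i)^2/8$. The right side increases with $i$ for
  $i\geq n$, and at $i=n$ it equals $(11-3\sqrt5)n^2/4>n^2$. This is again a
  contradiction.
\end{proof}

\subsection{Arbitrary sets of matrices}\label{reducible}
Now let $S\subseteq M_n(F)$ be arbitrary. The reduction to the previous case is due
to Markova (see~\cite{Shitov}), and we recall it. By Burnside's theorem we may
conjugate $S$ into block upper triangular form, in such a way that the diagonal
blocks in position $a$ generate $M_{n_a}(F)$, for $a=1,\ldots,r$. Let $\ell_a$ be
the length of this set of blocks, and let $h=\sum_a(\ell_a+1)$.

Cut a word of length $h$ into pieces $w_1\cdots w_r$, where $w_a$ has length
$\ell_a+1$. Choose $u_a\in A_{\ell_a}$ with the same diagonal block in position $a$
as $w_a$. The product $(w_1-u_1)\cdots(w_a-u_a)$ vanishes in its first $a$ block
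columns, by induction on $a$. Hence
$$(w_1-u_1)(w_2-u_2)\cdots(w_r-u_r)=0.$$
Expanding, we find that the word lies in $A_{h-1}$. So by Lemma~\ref{irreducible},
$$\ell(S)+1\leq h<\sqrt5\,(n_1+\cdots+n_r)=\sqrt5\,n.$$
This completes the proof of Theorem~\ref{main}.

\subsection{Traces, and the remaining gap}\label{conclusion}
Bounds on length control how many traces are needed to tell two tuples of matrices
apart.

\begin{corollary}\label{traces}
  Let $G=(G_1,\ldots,G_d)$ and $H=(H_1,\ldots,H_d)$ be tuples of $n\times n$
  matrices over a field. If $\tr w(G)=\tr w(H)$ for every word $w$ of length less
  than $2\sqrt5\,n-1$, then this holds for every word.
\end{corollary}
\begin{proof}
  Apply Theorem~\ref{main} to the matrices $G_c\oplus H_c$, of size $2n$. The
  difference of the traces of the two blocks is a linear function which vanishes on
  a spanning set of the algebra that they generate.
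\end{proof}

By Specht's theorem~\cite{Specht}, complex matrices $G$ and $H$ are unitarily
similar exactly when $\tr w(G,G^*)=\tr w(H,H^*)$ for all words $w$. So it is enough
to test the words of length less than $4.48\,n$. In characteristic zero, traces of
words generate the invariants of tuples under simultaneous
conjugation~\cite{Procesi}. So the invariants of degree less than $4.48\,n$ are
separating, where the bound of Derksen and Makam~\cite{DerksenMakam} is of order
$n\log n$. Both statements are optimal up to the constant: the traces of the
positive powers of a cyclic permutation matrix vanish below the $n$th, and an
$n$-cycle is distinguished from a direct sum of shorter blocks only in degree
comparable to $n$. For instance, a $2r$-cycle and a direct sum of two $r$-cycles
have equal traces on all words in the matrix and its adjoint of length less than
$r$.

Finally, we indicate what separates Theorem~\ref{main} from Paz's conjecture. If
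the second term of the maximum in Theorem~\ref{growth} could be removed, the count
in Lemma~\ref{irreducible} would apply with $g=n$ and would give exactly
$\ell(S)\leq 2n-2$. In that second term we pay $p(j)$ twice:
\begin{enumerate}
\item Once for the descents, each of which may lower the boundary by only one.
\item Once for the first $s$ subspaces in Lemma~\ref{extend}, which have to be
  discarded before the chain becomes regular.
\end{enumerate}
We do not know whether both costs can be incurred in a full matrix algebra. The
exact constant remains open.

\end{document}
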